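\documentclass[a4paper,oneside,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{geometry}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\IP}{\mathbb{P}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\KK}{\mathfrak{K}}
\newcommand{\Tr}{\operatorname{Tr}_{\IZ}}
\newcommand{\proof}{\noindent\textit{Proof:} }
\newcommand{\qed}{\hfill$\square$\medskip}

\title{The Directed Abelian Sandpile has a Scaling Limit, Governed by a Quantised Heat Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{center}
\small\textsc{Abstract:} We stabilise $n$ chips placed at the origin in an abelian sandpile with a directed toppling rule, and normalise the result as for drifted internal diffusion limited aggregation. For every such rule, in every dimension $d\geq2$, the odometer and the density of chips converge, and the limit solves a fully nonlinear parabolic obstacle problem. For nearest-neighbour rules we identify the equation and prove that the cluster converges to a bounded shape. For the planar sandpile of Dhar and Ramaswamy the equation is $2w_t=\lfloor w_{yy}\rfloor$, and we solve it. The limiting shape has two straight sides and a flat end. It is divided into bands across which the density is affine, and the edges of the bands move as repelling and annihilating particles.
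\normalsize

\bigskip

\textbf{Keywords:} Abelian Sandpile, Limiting Shape, Parabolic Free Boundary Problem, Crystalline Flow\footnote{\textbf{MSC classes:} 60K35, 35K55, 35R35.}.
\end{center}

\newpage
\tableofcontents

\section{Introduction}

The abelian sandpile goes back to Bak, Tang and Wiesenfeld \cite{BTW} and to Dhar \cite{Dhar}. Chips sit on the sites of a lattice, and a site that holds too many of them topples, passing one chip along each outgoing edge. Started from $n$ chips at the origin, it is a deterministic relative of internal Diffusion Limited Aggregation (iDLA) \cite{DF}.

For symmetric steps the two models behave very differently. The iDLA cluster fills a Euclidean ball \cite{LBG}, and so do the rotor-router cluster and the divisible sandpile \cite{LP}. The abelian sandpile draws an intricate pattern instead. Pegden and Smart \cite{PS} proved that this pattern has a scaling limit, which solves an elliptic obstacle problem. Levine, Pegden and Smart \cite{LPS} then identified the equation on $\IZ^2$ in terms of an Apollonian circle packing. Bou-Rabee extended the convergence to random backgrounds \cite{BR1} and found the equation for the F-lattice \cite{BR2}. Solving such equations is a separate problem. Exact descriptions of patterns have been proposed in the physics literature \cite{Ost,DSC}, and the limiting shape is known on the comb \cite{KSU}.

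A drift changes the problem from elliptic to parabolic. Lucas \cite{Lucas} showed that drifted iDLA and the drifted divisible sandpile have width $n^{1/(d+1)}$ and length $n^{2/(d+1)}$, and that both converge to a true heat ball, a domain with a mean value property for caloric functions. Abelian sandpiles with a preferred direction are older: the model of Dhar and Ramaswamy \cite{DR} was the first sandpile whose avalanche exponents were computed exactly. Its planar single-source problem has been studied combinatorially in \cite{IKL}, but to our knowledge no scaling limit was known.

This paper proves that the limit exists for all directed rules, identifies its equation for the walks of \cite{Lucas}, and solves the equation for the planar model of \cite{DR}.

Fix $d\geq2$. Points are written $x=(y,t)$, with \emph{space} $y\in\IR^{d-1}$ and \emph{time} $t\in\IR$. A \emph{directed rule} is a list of steps $z_i=(\zeta_i,\tau_i)\in\IZ^d$, $1\leq i\leq N$, possibly with repetitions, which span $\IR^d$ and satisfy
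\begin{equation}\label{directed}
\tau_i\geq0\ \text{ for all } i,\qquad \sum_i\zeta_i=0 .
\end{equation}
Any spanning list of lattice vectors contained in a closed half-space through the origin takes this form after a rational linear change of coordinates. Let $\tau=\sum\tau_i>0$, let $\Lambda$ be the group generated by the steps, and let $\nu$ be its index in $\IZ^d$. A site $x\in\Lambda$ holding at least $N$ chips topples by sending one chip to each of $x+z_1,\dots,x+z_N$. Starting from $n$ chips at the origin, let $u_n(x)$ be the number of topplings at $x$ (the \emph{odometer}) and $s_n(x)$ the final number of chips.

Put $L=n^{1/(d+1)}$. For $\xi=(y,t)\in\IR^d$, let $[\xi]$ be a point of $\Lambda$ nearest to $(Ly,L^2t)$. The normalised odometer, configuration and cluster are
$$\bar u_n(\xi)=L^{-2}u_n([\xi]),\qquad \bar s_n(\xi)=s_n([\xi]),\qquad \mathcal A_n=\{(y/L,t/L^2):u_n(y,t)>0\}.$$
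The toppling operator and the associated heat operator are
$$\K v(x)=\sum_i\big(v(x-z_i)-v(x)\big),\qquad \KK f=\frac12\sum_i(\zeta_i\cdot\nabla_y)^2f-\tau f_t .$$
Let $\Phi$ be the heat kernel with $\KK\Phi=-\nu\delta_0$ and $\Phi=0$ for $t<0$. For a symmetric matrix $A$ of size $d-1$ and $b\in\IR$, write $P_{A,b}(y,t)=\frac12y\cdot Ay+bt$. Let $\Gamma$ be the set of pairs $(A,b)$ for which some $v:\Lambda\to\IZ$ satisfies
\begin{equation}\label{Gamma}
\K v\leq N-1,\qquad v=P_{A,b}+o(|y|^2+|t|)\ \text{ at infinity},
\end{equation}
and set $F(A)=\inf\{b:(A,b)\in\Gamma\}$. The Hessian $D^2$ is always taken in space.

\begin{theorem}\label{thm1}
For every directed rule there is a function $w$ with the following properties:
\begin{enumerate}
\item $\bar u_n\to w$ uniformly on compact subsets of $\IR^d\setminus\{0\}$, and $\bar s_n\to\sigma:=\KK w+\nu\delta_0$ weakly-$*$ in $L^\infty(\IR^d)$.
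\item $w$ vanishes for $t<0$. For $t>0$ it is the only solution, in the sense of section \ref{effective}, of
\begin{equation}\label{PDE}
\min\big(w,\ w_t-F(D^2w)\big)=0
\end{equation}
such that $\Phi-Ct\leq w\leq\Phi$ for some constant $C$.
\end{enumerate}
\end{theorem}

The next theorem concerns the walks of \cite{Lucas}. Let $\Delta g(y)=\sum_{y'\sim y}(g(y')-g(y))$ be the Laplacian of $\IZ^{d-1}$. Define the \emph{integer trace} $\Tr A$ as the least integer $k$ for which some $g:\IZ^{d-1}\to\IZ$ satisfies $\Delta g\leq k$ and $g=\frac12y\cdot Ay+o(|y|^2)$.

\begin{theorem}\label{thm2}
Let the rule consist of $\alpha\geq1$ copies of each of $\pm e_1,\dots,\pm e_{d-1}$ and $\beta\geq1$ copies of $e_d$, and put $p=\beta/N$.
\begin{enumerate}
\item $\mathcal A_n$ converges to the closure of $D=\{w>0\}$ in the Hausdorff distance.
\item The function $F$ is given by
$$F(A)=\left\lfloor\frac{1-p}{2(d-1)p}\,\big(\Tr A-2(d-1)\big)\right\rfloor .$$
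\item The set $D$ is bounded.
\end{enumerate}
\end{theorem}

The true heat ball corresponds to the function $\frac{1-p}{2(d-1)p}\operatorname{tr}A$ minus a constant. Passing to the sandpile thus quantises the heat equation twice, once in space and once in time. For $d=2$ we have $\Tr A=\lceil A\rceil$. For $d=3$ the sets $\{\Tr\leq k\}$ are translates of the Apollonian set determined in \cite{LPS}. The equation is therefore explicit in both dimensions.

Finally, take the planar Dhar--Ramaswamy rule, with steps $(1,1)$ and $(-1,1)$. Up to a change of coordinates, a site of $\IZ^2$ with two chips sends one north and one east.

\begin{theorem}\label{thm3}
For the planar Dhar--Ramaswamy rule:
\begin{enumerate}
\item $F(c)=(\lceil c\rceil-1)/2$. Thus $2w_t=\lfloor w_{yy}\rfloor$, where the right side may take any value in $[k-1,k]$ when $w_{yy}$ equals an integer $k$.
\item There are times $0<T_0<T<\infty$ and a continuous function $R$, strictly increasing on $[0,T_0]$ and constant on $[T_0,T]$, such that
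$$\{w>0\}=\{(y,t):0<t<T,\ |y|<R(t)\}.$$
The cluster $\mathcal A_n$ converges to the closure of this set in the Hausdorff distance, and $R(t)=\sqrt{3t\log(1/t)}+O(\sqrt t)$ as $t\to0$.
\item For $0<t<T$ there are finitely many points $0<a_1<\dots<a_J=R(t)$, of which the first $m+M$ form an \emph{inner chain} and the last $M$ an \emph{outer chain} ($m,M\geq1$), such that
\begin{equation}\label{profile}
w(y,t)=\frac12\sum_{\rm outer}(a_j-|y|)_+^2-\frac12\sum_{\rm inner}(a_j-|y|)_+^2 .
\end{equation}
They move according to
\begin{equation}\label{ODE}
\dot a_j=\frac12\sum_{\substack{i=j\pm1\\ \text{in the chain of }j}}\frac1{a_j-a_i}.
\end{equation}
A point that reaches $0$ is deleted, and so are an inner and an outer point that meet. At time $T$ the last three points are deleted together.
\item The density $\sigma(\cdot,t)$ is even. It equals $0$ on $(0,a_1)$, falls affinely from $1$ to $0$ between consecutive inner points, equals $1$ between the two chains, and rises affinely from $0$ to $1$ between consecutive outer points.
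\end{enumerate}
\end{theorem}

In particular, the pile has length $(T+o(1))n^{2/3}$ and half-width $(R(T)+o(1))n^{1/3}$, and it keeps its full width up to its far end. The slope $w_y$ solves the one-dimensional crystalline heat equation. Facet equations such as (\ref{ODE}) are classical in that theory \cite{AG,Taylor,GK}. What is new here is that the sandpile obeys them.

The proof of Theorem \ref{thm1} adapts the strategy of Pegden and Smart \cite{PS}, from whom we take the gluing of integer supersolutions by minima and the use of points of twice differentiability. Because the rule is directed, the pieces to be glued need no control at their future end. For Theorem \ref{thm2}, a minimum over the past turns a supersolution into a function of space alone, which reduces the equation to one dimension lower. For Theorem \ref{thm3}, we build solutions from (\ref{ODE}) and use an energy estimate to start them from a point mass.

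\section{Heuristics}

Nothing in this section is used in the proofs. For the planar Dhar--Ramaswamy rule, away from the origin,
$$u_n(y,t)=\left\lfloor\frac{u_n(y-1,t-1)+u_n(y+1,t-1)}2\right\rfloor,$$
and a chip stays behind exactly when the rounding has an effect. One might guess that this happens half of the time, which would lead to a heat ball filled at density $1/2$.

The guess is wrong. The odometer has height $L^2$ and width $L$, so its second differences are of the same order as the rounding error, and the two interact. The minimum of a row never decreases, so a slightly convex profile does not sink. On the other hand, $(y-t)/2$ solves the recursion and sinks at speed $1/2$, and it drags down any concave profile. The speed therefore jumps from $-1/2$ to $0$ when the curvature crosses $0$. Adding the integer-valued caloric polynomial $(y^2+t)/2$ preserves the recursion, so the same jump occurs at every integer curvature. This suggests the equation $2w_t=\lfloor w_{yy}\rfloor$.

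\section{Directed sandpile}

\subsection{Definitions and notations}

Constants $C,c_0>0$ depend only on the rule unless stated otherwise. For $B\subset\Lambda$, let $B^\circ$ be the set of $x\in B$ such that $x-z_i\in B$ for all $i$. A \emph{supersolution in $B$} is a function $v:B\to\IZ$ with $\K v\leq N-1$ on $B^\circ$. By (\ref{directed}), adding $k\cdot y+j$, with $k\in\IZ^{d-1}$ and $j\in\IZ$, to a supersolution gives a supersolution. We use the backward cylinders
$$Q_\ell=\{(y,t)\in\Lambda:|y|\leq\ell,\ -\ell^2\leq t\leq0\}.$$
Since no step goes back in time,
\begin{equation}\label{causal}
Q_{\ell/2}\subset Q_\ell^\circ\qquad\text{for all large }\ell .
\end{equation}
For every real function $f$ we have
\begin{equation}\label{floor}
\K\lfloor f\rfloor<\K f+N .
\end{equation}
Let $X_r$ be the continuous-time walk from $0$ that makes each step $z_i$ at rate $1$. Its Green function $G(x)=\int_0^\infty\IP(X_r=x)\,dr$ vanishes for $t<0$ and satisfies $\K G=-\delta_0$. Let $Y_k$ be the discrete-time walk whose steps are uniform among $-z_1,\dots,-z_N$. Its generator is $\K/N$.

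\subsection{Least action and comparison}

Call $v:\Lambda\to\IZ_{\geq0}$ \emph{admissible} if $n\delta_0+\K v\leq N-1$. By (\ref{floor}), $\lfloor nG\rfloor$ is admissible. We recall the least action principle \cite{FLP}. The toppling counts never exceed an admissible function, because the first toppling to do so would take place at a site with at most $N-1$ chips. If every unstable site is eventually toppled, the limiting counts are themselves admissible. Hence $u_n$ is the least admissible function, and
\begin{equation}\label{basic}
0\leq u_n\leq nG,\qquad s_n=n\delta_0+\K u_n\in[0,N-1].
\end{equation}

\begin{lemma}\label{discomp}
Suppose that $0\notin B$, that $v\geq0$ is a supersolution in $B$, and that $v\geq u_n$ on $B\setminus B^\circ$. Then $v\geq u_n$ on $B$.
\end{lemma}

\proof Let $u'=\min(u_n,v)$ on $B$ and $u'=u_n$ elsewhere. Where $u'(x)=u_n(x)$ we have $\K u'(x)\leq\K u_n(x)$. Any other $x$ lies in $B^\circ$ and has $u'(x)=v(x)$, so $\K u'(x)\leq\K v(x)\leq N-1$. Thus $u'$ is admissible, and $u_n\leq u'$. \qed

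\subsection{Limiting odometer}

\subsubsection{Normalisation}

Explicitly, $\Phi(\cdot,t)$ is $\nu/\tau$ times the centred Gaussian density with covariance $(t/\tau)\sum_i\zeta_i\otimes\zeta_i$. The following lemma is a standard consequence of the local central limit theorem; see \cite{Lucas} for the nearest-neighbour case.

\begin{lemma}\label{green}
For $t\geq0$,
\begin{equation}\label{gauss}
G(y,t)\leq C(1+t)^{-\frac{d-1}2}\exp\Big(-\frac{c_0|y|^2}{1+t+|y|}\Big).
\end{equation}
The functions $\bar G_n(\xi)=L^{d-1}G([\xi])$ converge to $\Phi$ uniformly on compact subsets of $\IR^d\setminus\{0\}$, and in $L^1(\{t\leq t_1\})$ for every $t_1$.
\end{lemma}

\proof The walk $X$ is aperiodic on $\Lambda$ and has mean velocity $(0,\tau)$. Put $x'=x-(0,r\tau)$, and let $\gamma$ be the centred Gaussian density on $\IR^d$ with covariance $\sum z_i\otimes z_i$. The local central limit theorem \cite{Spitzer} gives
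$$\IP(X_r=x)=\nu r^{-d/2}\big(\gamma(x'/\sqrt r)+o(1)\big),$$
uniformly in $x\in\Lambda$. Splitting the walk at time $r/2$ and applying Bernstein's inequality to one of the halves gives
$$\IP(X_r=x)\leq C(1+r)^{-d/2}\exp\big(-c_0|x'|^2/(1+r+|x'|)\big).$$
Integration in $r$ yields (\ref{gauss}).

Let $\xi_n\to(y,t)$ with $t>0$. In the integral defining $G([\xi_n])$, substitute $r=\tau^{-1}t([\xi_n])+L\rho$. By dominated convergence, the integral over $\rho$ produces the spatial marginal of the Gaussian, and $\bar G_n(\xi_n)\to\Phi(y,t)$. If $t\leq0$ and $(y,t)\neq0$, then $\bar G_n(\xi_n)\to0$ by (\ref{gauss}). The same bound gives an integrable majorant on $\{\delta\leq t\leq t_1\}$, and shows that $\bar G_n$ has mass at most $C(\delta+L^{-2})$ on $\{t\leq\delta\}$. The convergence in $L^1$ follows. \qed

\begin{lemma}\label{compact}
Every sequence of integers tending to infinity has a subsequence along which $\bar s_n\to\sigma$ weakly-$*$ and
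$$\bar u_n\to w=\Phi-\nu^{-1}\Phi*\sigma$$
uniformly on compact subsets of $\IR^d\setminus\{0\}$. Here $0\leq\sigma\leq(N-1)\mathbf 1_{t\geq0}$, and for $t>0$,
\begin{equation}\label{sandwich}
\max\big(0,\Phi-(N-1)t/\tau\big)\leq w\leq\Phi .
\end{equation}
\end{lemma}

\proof The function $u_n-nG+G*s_n$ is annihilated by $\K$, vanishes for $t<0$, and is bounded on each set $\{t\leq t_1\}$. The time coordinate of $Y_k$ decreases to $-\infty$, so this function is zero by optional stopping. After normalisation, $\bar u_n=\bar G_n-\nu^{-1}\bar G_n*\bar s_n$ at the normalised lattice points.

Extract a weak-$*$ limit $\sigma$ of $\bar s_n$. By Lemma \ref{green}, $(\bar G_n-\Phi)*\bar s_n\to0$ uniformly on $\{t\leq t_1\}$. The functions $\Phi*\bar s_n$ are locally equicontinuous, since translation is continuous in $L^1$, and they converge pointwise to $\Phi*\sigma$. This proves the convergence. The bounds follow from $\int\Phi(y,t)\,dy=\nu/\tau$. \qed

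\subsubsection{The effective equation}\label{effective}

We write $A'<A$ when $A-A'$ is positive definite. Call $(A,b)$ \emph{approachable} if, for every $\eta>0$, there are arbitrarily large $\ell$ for which one can find a supersolution $v$ in $Q_\ell$ and an affine function $\lambda(y)$ with
$$|v-P_{A,b}-\lambda|\leq\eta\ell^2\quad\text{on }Q_\ell .$$
Every element of $\Gamma$ is approachable. The next lemma is almost a converse.

\begin{lemma}[Gluing]\label{glue}
If $(A,b)$ is approachable, $A'<A$ and $b'>b$, then $(A',b')\in\Gamma$.
\end{lemma}

\proof Write $P=P_{A,b}$ and $P'=P_{A',b'}$. Choose $\kappa>0$ such that $P-P'\geq\kappa(|y|^2+|t|)$ for $t\leq0$. Take $\eta=\kappa/16$, a large $\ell$, and $v$ as in the definition.

For $x_0\in\Lambda$, the function $P'(x)-P'(x-x_0)$ is affine in $y$ and does not depend on $t$. Rounding the coefficients of an affine function to integers costs only $O(\ell)$ on $x_0+Q_\ell$. Hence there is a supersolution $v_{x_0}(x)=v(x-x_0)+k\cdot y+j$ in $x_0+Q_\ell$ such that
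$$\big|v_{x_0}(x)-P'(x)-(P-P')(x-x_0)\big|\leq2\eta\ell^2 .$$
Define
$$V(x)=\min\{v_{x_0}(x):x_0\in\Lambda,\ x\in x_0+Q_\ell\}.$$
Every candidate is at least $P'(x)-2\eta\ell^2$, and the candidate $x_0=x$ is at most $P'(x)+2\eta\ell^2$. So $V-P'$ is bounded.

If $x_0$ attains the minimum, then $(P-P')(x-x_0)\leq4\eta\ell^2=\kappa\ell^2/4$. Thus $x-x_0\in Q_{\ell/2}$, and by (\ref{causal}) all the sites $x-z_i$ lie in $x_0+Q_\ell$. At those sites $V\leq v_{x_0}$, so $\K V(x)\leq\K v_{x_0}(x)\leq N-1$. \qed

The function $F$ is finite. Indeed, $\K P_{A,b}$ is the constant $\frac12\sum\zeta_i\cdot A\zeta_i-\tau b$. If this constant is at most $0$, then $\lfloor P_{A,b}\rfloor$ satisfies (\ref{Gamma}), by (\ref{floor}). Conversely, if $v$ satisfies (\ref{Gamma}), then $\IE(v-P_{A,b})(Y_k)=o(k)$, which forces $\K P_{A,b}\leq N-1$.

By Lemma \ref{glue}, $F(A')\leq F(A)$ whenever $A'<A$. As $F$ may be discontinuous, we introduce
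$$F_*(A)=\lim_{\epsilon\downarrow0}F(A-\epsilon I),\qquad F^*(A)=\lim_{\epsilon\downarrow0}F(A+\epsilon I).$$
A \emph{solution} of (\ref{PDE}) on $\{t>t_0\}$ is a continuous function $w\geq0$, with $w_t$ and $D^2w$ in $L^q_{\rm loc}$ for every $q<\infty$, such that
\begin{equation}\label{sol}
w_t\geq F_*(D^2w)\ \text{ a.e.},\qquad w_t\leq F^*(D^2w)\ \text{ a.e. on }\{w>0\}.
\end{equation}

\subsubsection{Parabolic potential theory}

We use three classical facts.
\begin{itemize}
\item[(P1)] If $f$ and $\KK f$ are bounded in a cylinder, then on any smaller cylinder the $L^q$ norms of $f_t$ and $D^2f$, for $1<q<\infty$, are controlled by these two bounds \cite[Chapter VII]{Lieb}.
\item[(P2)] If $f$ is continuous and $f_t,D^2f\in L^q_{\rm loc}$ for all $q<\infty$, then at almost every $\xi$,
$$f(\xi+(y,t))=f(\xi)+\nabla_yf(\xi)\cdot y+P_{D^2f(\xi),f_t(\xi)}(y,t)+o(|y|^2+|t|).$$
This is the Sobolev--Poincar\'e inequality applied at Lebesgue points of the derivatives; see \cite{CFKS}.
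\item[(P3)] Let $f$ be as in (P2) inside a bounded cylinder, and continuous on its closure. If $f\leq0$ on the bottom and on the lateral side, and $f$ is positive somewhere, then the set $\{f>0,\ D^2f\leq0,\ f_t\geq0\}$ has positive measure. This follows from the Aleksandrov--Bakel'man--Krylov--Tso estimate \cite{Tso}, \cite[Chapter VII]{Lieb}.
\end{itemize}

\begin{lemma}[Comparison]\label{comp}
Let $w,w'$ be solutions on $\{t>t_0\}$ that are continuous up to $t=t_0$. Suppose that $w\to0$ as $|y|\to\infty$, uniformly on bounded time intervals. If $w\leq w'+\delta_0'$ at time $t_0$, where $\delta_0'\geq0$, then the same holds at all later times.
\end{lemma}

\proof Suppose that $w-w'-\delta_0'=2\delta>0$ at a point $\xi$ with time less than $t_1$. Choose $\rho>|y(\xi)|$ such that $w\leq\delta$ when $|y|=\rho$ and $t_0\leq t\leq t_1$. For small $\epsilon>0$, the function
$$f=w-w'-\delta_0'-\delta-\epsilon\big(\rho^2-|y|^2+t-t_0\big)$$
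is positive at $\xi$. It is nonpositive on the bottom and on the side of the cylinder $\{|y|\leq\rho,\ t_0\leq t\leq t_1\}$. By (P3), on a set of positive measure,
$$w>0,\qquad D^2w\leq D^2w'-2\epsilon I,\qquad w_t\geq w'_t+\epsilon .$$
But almost everywhere on that set,
$$w_t\leq F^*(D^2w)\leq F(D^2w+\tfrac\epsilon2I)\leq F(D^2w'-\epsilon I)\leq F_*(D^2w')\leq w'_t ,$$
a contradiction. \qed

\subsubsection{Convergence of the odometer function}

\begin{lemma}\label{issol}
Every limit $w$ given by Lemma \ref{compact} is a solution on $\{t>0\}$.
\end{lemma}

\proof For $t>0$ we have $\KK w=\sigma$, so (P1) gives the required regularity. Let $\xi$ be a point with positive time at which the expansion (P2) holds. Put $A=D^2w(\xi)$, $b=w_t(\xi)$, $P=P_{A,b}$ and $x_n=[\xi]$.

Fix $\eta>0$. For every sufficiently small $r>0$ and all large $n$ in the subsequence, there is an affine function $\lambda(y)$ such that, with $\ell=rL$,
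\begin{equation}\label{taylor}
|u_n(x_n+x)-P(x)-\lambda(y)|\leq\eta\ell^2\qquad\text{for }x\in Q_\ell .
\end{equation}
The cylinder $x_n+Q_\ell$ misses the origin, so $u_n$ is a supersolution there. Hence $(A,b)$ is approachable, and Lemma \ref{glue} gives $F_*(A)\leq b$.

Now suppose that $w(\xi)>0$ and $F^*(A)<b$. Then there is $(A',b')\in\Gamma$ with $A'>A$ and $b'<b$. Let $v$ be the corresponding function in (\ref{Gamma}), and let $P'=P_{A',b'}$. Choose $\kappa>0$ such that $P'-P\geq\kappa(|y|^2+|t|)$ for $t\leq0$. Use (\ref{taylor}) with $\eta=\kappa/32$, and with $r$ so small that $u_n\geq\kappa\ell^2$ on $x_n+Q_\ell$ for large $n$. This is possible because $w(\xi)>0$.

For large $n$ we have $|v-P'|\leq\eta\ell^2$ on $Q_\ell$. Rounding coefficients as before, we obtain a supersolution $\tilde v(x)=v(x)+k\cdot y+j$ with
$$\Big|\tilde v(x)-u_n(x_n+x)-(P'-P)(x)+\frac{\kappa\ell^2}8\Big|\leq\frac{3\kappa\ell^2}{32}\qquad\text{for }x\in Q_\ell .$$
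This supersolution is nonnegative on $Q_\ell$. It exceeds $u_n(x_n+\cdot)$ on $Q_\ell\setminus Q_{\ell/2}$, where $P'-P\geq\kappa\ell^2/4$. Yet $\tilde v(0)<u_n(x_n)$. In view of (\ref{causal}), this contradicts Lemma \ref{discomp}. \qed

\noindent\textit{Proof of Theorem \ref{thm1}:} Two solutions lying between $\Phi-Ct$ and $\Phi$ differ by at most $Ct_0$ at time $t_0$, and hence at all later times, by Lemma \ref{comp}. Letting $t_0\downarrow0$ shows that they are equal. By Lemmas \ref{compact} and \ref{issol}, every subsequential limit of $\bar u_n$ is such a solution. So the limit $w$ is unique, and it determines $\sigma=\KK w+\nu\delta_0$. \qed

\section{Nearest-neighbour rules with drift}

In this section we prove Theorem \ref{thm2}. Here $\Lambda=\IZ^d$, $N=2(d-1)\alpha+\beta$, and
$$\K v(y,t)=\alpha\,\Delta v(\cdot,t)(y)+\beta\big(v(y,t-1)-v(y,t)\big).$$

\subsection{The equation}

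The integer trace is well defined: $\lfloor\frac12y\cdot Ay\rfloor$ has bounded Laplacian, and averaging along simple random walk shows that every possible $k$ is at least $\operatorname{tr}A$.

\begin{lemma}\label{reduction}
$F(A)$ is the least integer $j$ such that $\alpha\Tr A-\beta j\leq N-1$.
\end{lemma}

\proof If $j$ satisfies this inequality and $g$ realises $\Tr A$, then $g(y)+jt$ satisfies (\ref{Gamma}). So $F(A)\leq j$.

Conversely, let $v$ satisfy (\ref{Gamma}) for $(A,b)$, and put $j=\lfloor b\rfloor$. For $t\leq0$,
$$v(y,t)-(j+1)t=\tfrac12y\cdot Ay+(j+1-b)|t|+o(|y|^2+|t|),$$
with $j+1-b>0$. Therefore
$$g(y)=\min_{t\leq0}\big(v(y,t)-(j+1)t\big)$$
is a well-defined integer, and $g=\frac12y\cdot Ay+o(|y|^2)$.

Fix $y$, and let $t$ be the \emph{earliest} time at which the minimum is attained. The value at time $t-1$ is larger by at least $1$, which means that $v(y,t-1)-v(y,t)\geq-j$. Also $g\leq v(\cdot,t)-(j+1)t$, with equality at $y$, so $\Delta g(y)\leq\Delta v(\cdot,t)(y)$. Hence
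$$\alpha\Delta g(y)-\beta j\leq\K v(y,t)\leq N-1 .$$
This holds for all $y$, so $\alpha\Tr A-\beta j\leq N-1$. Since $b\geq j$, the lemma follows. \qed

The inequality in the lemma is equivalent to $\beta(j+1)>\alpha(\Tr A-2(d-1))$. As $\alpha/\beta=\frac{1-p}{2(d-1)p}$, point 2 of Theorem \ref{thm2} follows.

When $d=2$, an integer sequence whose second differences take the values $\lfloor A\rfloor$ and $\lceil A\rceil$ with mean $A$ shows that $\Tr A=\lceil A\rceil$. In any dimension, adding $y_1(y_1+1)/2$ to $g$ raises its Laplacian by $1$. This is why the sets $\{\Tr\leq k\}$ are translates of each other.

\subsection{Convergence of domains}

\begin{lemma}\label{nondeg}
Let $\ell$ be large. If $u_n(x_0)>0$ and $0\notin x_0+Q_\ell$, then $u_n\geq\ell^2/10$ somewhere in $x_0+Q_\ell$.
\end{lemma}

\proof Let $v(y,t)=\sum_iy_i(y_i+1)/2-t$. Then $\K v=(d-1)\alpha+\beta\leq N-1$. Moreover $v\geq0$ on $Q_\ell$, and $v\geq\ell^2/10$ on $Q_\ell\setminus Q_{\ell/2}$. If the conclusion failed, Lemma \ref{discomp} would give $u_n(x_0)\leq v(0)=0$. \qed

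By (\ref{basic}) and (\ref{gauss}), $\bar u_n<1/10$ outside a compact set that does not depend on $n$. Lemma \ref{nondeg} with $\ell=L$ shows that the sets $\mathcal A_n$ are uniformly bounded. Each point of $D$ is a limit of points of $\mathcal A_n$, by Theorem \ref{thm1}. In particular $D$ is bounded.

Conversely, let $\xi\neq0$ be a limit of points of $\mathcal A_n$ along a subsequence. Lemma \ref{nondeg} with $\ell=rL$, for small $r>0$, shows that $w\geq r^2/10$ somewhere within distance $2r$ of $\xi$. So $\xi\in\overline D$. The origin also belongs to $\overline D$, by (\ref{sandwich}). This proves points 1 and 3 of Theorem \ref{thm2}.

\section{Properties of the planar cluster}

We now prove Theorem \ref{thm3}. The steps are $(\pm1,1)$, so $\Lambda=\{y\equiv t \bmod 2\}$ and $N=\nu=\tau=2$. We have
$$\KK=\partial_y^2-2\partial_t,\qquad \Phi(y,t)=\Phi_t(y)=(2\pi t)^{-1/2}e^{-y^2/2t},\qquad \Phi-t/2\leq w\leq\Phi .$$

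\subsection{The equation}

For $k\in\IZ$, the functions $q_k=k(y^2+t)/2$ and $(y-t)/2$ are integer-valued on $\Lambda$. They satisfy $\K q_k=0$ and $\K\big((y-t)/2\big)=1$. Their sum shows that $(k,(k-1)/2)\in\Gamma$. By monotonicity, $F(c)\leq(k-1)/2$ for $c\leq k$.

Now let $c>k-1$, and let $v$ satisfy (\ref{Gamma}) for $(c,b)$. The supersolution $v'=v-q_{k-1}$ tends to $+\infty$ along each row. Let $\mu_t$ be its minimum on row $t$. The inequality $\K v'\leq1$ gives $2\mu_t\geq2\mu_{t-1}-1$, so $\mu_t\geq\mu_{t-1}$ by integrality. Evaluating $v'$ at $y\in\{0,1\}$ and letting $t\to\infty$ gives $b\geq(k-1)/2$.

Thus $F(c)=(\lceil c\rceil-1)/2$, and (\ref{sol}) reads
\begin{equation}\label{stair}
\lceil w_{yy}\rceil-1\leq2w_t\leq\lfloor w_{yy}\rfloor\qquad\text{a.e.}
\end{equation}
The upper bound needs no restriction to $\{w>0\}$, since $w_t=w_{yy}=0$ almost everywhere on $\{w=0\}$. This proves point 1.

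\subsection{Faceted solutions}

Let $m,M\geq1$ and $J=m+2M$. Consider points $0<a_1<\dots<a_J$, with signs $\epsilon_j=+1$ for $j\leq m+M$ (the inner chain) and $\epsilon_j=-1$ otherwise (the outer chain). Assume that
\begin{equation}\label{balance}
\sum_j\epsilon_ja_j=0 .
\end{equation}
We call $f(y)=-\frac12\sum_j\epsilon_j(a_j-|y|)_+^2$ a \emph{faceted profile}. It is even and, by (\ref{balance}), of class $C^1$. On the positive half-line $f''$ starts at $-m$ and jumps by $\epsilon_j$ at $a_j$. So it rises in unit steps to $M$, and then falls in unit steps to $0$. It follows that $f'<0$ and $f>0$ on $(0,a_J)$. We also record that
\begin{equation}\label{shape}
f\text{ is concave on }[0,a_{m+1}],\qquad f(y)\geq\tfrac12(a_J-y)^2\ \text{ on }[a_{m+1},a_J].
\end{equation}

Set $\theta_j=1/(a_{j+1}-a_j)$ if $a_j$ and $a_{j+1}$ belong to the same chain, and $\theta_j=0$ for $j=0,\ m+M,\ J$. Then (\ref{ODE}) reads $2\dot a_j=\theta_{j-1}-\theta_j$.

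\begin{lemma}\label{facet}
Start from a faceted profile, move the points by (\ref{ODE}), and delete them as in Theorem \ref{thm3}. This defines a function $W(y,t)$ with the following properties.
\begin{enumerate}
\item $W(\cdot,t)$ is a faceted profile until a finite time, at which it vanishes. During a last interval of positive length, $m=M=1$.
\item Extended by zero, $W$ is a solution, and $\KK W$ is the function described in point 4 of Theorem \ref{thm3}.
\item The outermost point $a_J$ moves continuously. It is strictly increasing while $M\geq2$, and constant once $M=1$.
\item The energy $E(t)=\int_0^\infty W_{yy}^2\,dy$ is continuous, and $\dot E=-\sum_j\theta_j$ between deletions.
\end{enumerate}
\end{lemma}

\proof Consider first an interval of time without deletions. The sum of the points of each chain is constant. So (\ref{balance}) persists, and the points remain bounded.

For $y>0$, put
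$$\varphi(y)=2W_t(y,t)=\sum_j\epsilon_j(\theta_j-\theta_{j-1})(a_j-y)_+ .$$
The sums telescope within each chain. Hence $\varphi$ has slope $\epsilon_j\theta_j$ on $(a_j,a_{j+1})$, is constant on $(0,a_1)$, and vanishes on $[a_J,\infty)$. It therefore changes by $\epsilon_j$ across each gap inside a chain, and is constant between the chains.

Working inwards from $a_J$, we find that $\varphi_j:=\varphi(a_j)$ is the smaller of the two values of $W_{yy}$ on either side of $a_j$. Thus $W_{yy}-1\leq\varphi\leq W_{yy}$. Since $W_{yy}$ is an integer, this is (\ref{stair}). The same computation shows that $\KK W=W_{yy}-\varphi$ has the stated form.

Let $H$ be the sum of the logarithms of the gaps inside the chains. Then $\partial H/\partial a_j=2\dot a_j$, so $H$ is nondecreasing. The gaps are bounded above, so the gaps inside the chains stay bounded away from zero, and the velocities are bounded. Moreover $W(0,t)$ is positive and has derivative $-m/2$. Consequently, after a finite time, either $a_1=0$ or $a_{m+M}=a_{m+M+1}$, or both.

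Deleting these points changes neither the profile nor (\ref{balance}). At most three points are deleted. If none remains, then $J=3$, so $m=M=1$. If some remain, the profile is a nonzero $C^1$ function with compact support. Its second derivative then takes both signs, so the new values of $m$ and $M$ are at least $1$, and the motion can be restarted. There are finitely many deletions. The function $W$ is continuous, and $W_t$ and $W_{yy}$ are bounded. This proves points 1 and 2.

The outermost point is deleted only at the final time, and $2\dot a_J=\theta_{J-1}$ is positive exactly when $M\geq2$. This gives point 3.

Finally, $W_{yy}^2$ jumps by $\epsilon_j(2\varphi_j+1)$ at $a_j$. Summing by parts within each chain, and using $\varphi_{j+1}-\varphi_j=\epsilon_j$ there, we get
$$\dot E=\frac12\sum_j\epsilon_j(2\varphi_j+1)(\theta_j-\theta_{j-1})=-\sum_j\theta_j .$$
The energy is continuous at deletions because the intervals that disappear have length zero. \qed

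\textbf{Remark:} The last stage can be integrated. Its three points are $h$, $R-h$ and $R$, where $R$ is constant and $h(R-h)=(T-t)/2$, with $T$ the extinction time. The profile thus stays positive on the whole of $(-R,R)$ until time $T$. This is the origin of the flat end of the cluster.

\subsection{The point source}

\begin{lemma}\label{source}
There are arbitrarily small $t_*>0$ for which $w(\cdot,t_*)$ is a faceted profile.
\end{lemma}

\proof We first approximate the point mass. For $K\geq3$, take $m=M=K$. Let the inner points be $\delta,2\delta,\dots,2K\delta$, and let the outer points be $K$ distinct points of $(2K\delta,(2K+2)\delta)$ with mean $(2K+1)\delta$. Then (\ref{balance}) holds, and the profile $f_K$ satisfies
$$\int f_K=-\frac13\sum_j\epsilon_ja_j^3\geq\frac{\delta^3}3\big(8K^4-K^2(2K+1)^2\big)\geq\frac23K^4\delta^3 .$$
Dilate the points so that $\int f_K=1$. The support of $f_K$ then has size $O(K^{-1/3})$.

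Let $W^K$ be the solution built from $f_K$ by Lemma \ref{facet}. Since $0\leq\KK W^K\leq1$, Duhamel's formula gives
\begin{equation}\label{duhamel}
\Phi_t*f_K-t/2\leq W^K(\cdot,t)\leq\Phi_t*f_K .
\end{equation}
Hence $\limsup_K\sup_y|W^K-w|(y,t_1)\leq t_1/2$ for each $t_1>0$. By Lemma \ref{comp}, the same bound holds uniformly over all later times. As $t_1$ is arbitrary, $W^K\to w$ uniformly on $\{t\geq t_0\}$ for every $t_0>0$.

Fix a small $t_0$. In the rest of the proof, $K$ is large and constants may depend on $t_0$, but not on $K$. For $t\in[t_0/2,t_0]$, (\ref{duhamel}) gives $W^K(0,t)\geq1$. By the concavity in (\ref{shape}), $W^K(a_{m+1}/2,t)\geq1/2$, and the upper bound in (\ref{duhamel}) then forces $a_{m+1}\leq C$. The second part of (\ref{shape}) now gives $a_J\leq C$.

By (P1), $\int_{t_0/2}^{t_0}E(t)\,dt\leq C$. So $E\leq C$ at some time in $[t_0/2,3t_0/4]$. By point 4 of Lemma \ref{facet},
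$$\int_{3t_0/4}^{t_0}\sum_j\theta_j\,dt\leq C ,$$
and there is a time $t_K\in[3t_0/4,t_0]$ at which $\sum_j\theta_j\leq C$. At that time the gaps inside the chains are at least $1/C$. Since $a_J\leq C$, the number of points is bounded as well.

Pass to a subsequence along which $t_K\to t_*$, the integers $m$ and $M$ are constant, and all the points converge. The limiting profile is $w(\cdot,t_*)$, which is not zero. Points of the same chain have distinct limits. If $a_1$ tends to $0$, or if the two chains touch in the limit, we delete the points concerned, as in the proof of Lemma \ref{facet}. What remains is a faceted profile. \qed

By Lemma \ref{comp}, after each such time $t_*$ the function $w$ coincides with the solution given by Lemma \ref{facet}. This proves points 3 and 4 of Theorem \ref{thm3}, with $T$ the extinction time. It also shows that $\{w>0\}=\{0<t<T,\ |y|<R(t)\}$, where $R=a_J$.

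Let us determine $R$ for small $t$. Put $y_*=\sqrt{3t\log(1/t)}$, so that $\Phi(y_*,t)=t/\sqrt{2\pi}$. The bound $w\geq\Phi-t/2$ gives $R(t)\geq y_*-O(\sqrt t)$. In the other direction, concavity gives
$$\Phi(a_{m+1}/2,t)\geq w(0,t)/2\geq\Phi(0,t)/4 ,$$
so $a_{m+1}\leq C\sqrt t<y_*$. If $R(t)>y_*$, then (\ref{shape}) gives $(R(t)-y_*)^2\leq2\Phi(y_*,t)$. Hence $R(t)=y_*+O(\sqrt t)$.

In particular $R(0+)=0$, so $R$ is not constant near $0$, and $M\geq2$ at small times. Let $T_0$ be the time at which $M$ becomes $1$. Lemma \ref{facet} shows that $0<T_0<T$ and that $R$ has the stated monotonicity. We set $R(0)=0$, and $R(t)=R(T_0)$ for $t\geq T$.

\subsection{Bounds on the cluster}

Every point of $\{w>0\}$ is a limit of points of $\mathcal A_n$, by Theorem \ref{thm1}. It remains to exclude topplings away from this set. Lemma \ref{nondeg} has no analogue here, because constants solve the recursion. We use two barriers instead.

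\subsubsection{Horizontal bound}

Fix $t_1>0$, $y_1>R(t_1)$ and $\epsilon>0$. The function $w$ vanishes on $\{y_1\}\times[0,t_1]$. So for large $n$ we have $u_n\leq\epsilon^2L^2/2$ on the column $y=\lfloor Ly_1\rfloor$, up to time $L^2t_1$. Put $y_2=\lfloor Ly_1\rfloor+\lceil\epsilon L\rceil$ and
$$v(y,t)=\tfrac12(y_2-y)_+\big((y_2-y)_++1\big).$$
This is a nonnegative supersolution, since its second differences in $y$ are $0$ or $1$. It dominates $u_n$ on the column. Lemma \ref{discomp}, applied in $\{y\geq\lfloor Ly_1\rfloor,\ t\leq L^2t_1\}$, shows that $u_n=0$ for $y\geq y_2$ and $t\leq L^2t_1$.

The same holds on the left, by symmetry. Thus $\mathcal A_n\cap\{t\leq t_1\}$ is uniformly bounded. Since $R$ is continuous, every limit point $(y,t)$ of the clusters satisfies $|y|\leq R(t)$.

\subsubsection{Vertical bound}

Fix $\epsilon\in(0,1/4)$. By the horizontal bound, there is $\rho$ such that, for large $n$, all topplings up to time $(T+1)L^2$ take place in $|y|\leq\rho L$. Since $w(\cdot,T)=0$, we have $u_n\leq\epsilon L^2$ on the row $t_n=\lfloor TL^2\rfloor$ for large $n$. Put $k=\lceil\epsilon L^2+(t_n+\rho L)/2\rceil$ and
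$$v(y,t)=\big(k+(y-t)/2\big)_+ .$$
Writing $j=k+(y-t)/2$, we have $\K v=(j+1)_+-j_+\leq1$. Also $v\geq u_n$ on the row $t_n$. By Lemma \ref{discomp}, $u_n\leq v$ for all $t\geq t_n$.

Consider the row $t=2k+\lceil\rho L\rceil=(T+2\epsilon)L^2+O(L)$. There $u_n$ vanishes for $|y|\leq\rho L$ because $v$ does, and it vanishes elsewhere by the choice of $\rho$. So no site of that row topples, and no chip reaches a later row. As $\epsilon$ is arbitrary, $\mathcal A_n$ converges to the closure of $\{w>0\}$. This completes the proof of Theorem \ref{thm3}.

\section{Conclusion}

Every directed abelian sandpile has a limit under the normalisation of drifted iDLA. In the cases of Theorems \ref{thm2} and \ref{thm3}, $w$ has bounded support, and the identity $\sigma=\KK w+\nu\delta_0$ gives
$$\int\phi\,\sigma\,dy\,dt=\nu\,\phi(0)$$
for every smooth $\phi$ with $\frac12\sum(\zeta_i\cdot\nabla_y)^2\phi+\tau\phi_t=0$. The mean value property of the true heat ball therefore survives, with the uniform measure replaced by the density of chips. For the planar Dhar--Ramaswamy rule, that density and its support are described completely by (\ref{profile}) and (\ref{ODE}).

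Three questions are left open. We have no closed form for the constants $T_0$, $T$ and $R(T)$. For a general directed rule we have proved convergence of the odometer and of the density, but not of the set of toppled sites. Finally, our proof relies on (\ref{causal}), so it does not cover drifted rules whose steps are not contained in a half-space.

\end{document}
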